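# Rigid interfaces in the continuum Widom–Rowlinson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuum Widom–Rowlinson model with a smooth, radial, finite-range repulsion between unlike particles has Gibbs measures that are not translation invariant, in every dimension $d\ge4$ and at all large activities. For each hyperplane there is a Gibbs measure in which the two pure phases occupy the two sides, separated by an interface of bounded width. This answers, for $d\ge 4$, a question recorded by Georgii. No lattice pins the interface, so the broken symmetry is continuous. Our approach is to bend the interface by a deformation that is a rotation to first order. The main tool is a theorem identifying the microscopic stress of the interface, under arbitrary boundary conditions, with its surface tension.

## 1. Introduction and results

### 1.1 Introduction

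Few models of particles in the continuum have a well understood phase transition. The best known is that of Widom and Rowlinson [WR70], in which particles carry types and only unlike particles repel. Ruelle [Rue71] proved non-uniqueness of Gibbs measures for a hard-core repulsion, and Lebowitz and Lieb [LL72] did so for a soft one. Random-cluster proofs were given in [CCK95, GH96], and Adams and Eyers [AE17] treated a repulsion acting along Delaunay edges. For two types with hard cores and large activities, non-uniqueness occurs only when the activities are equal [DH18]. The phases constructed in these works are translation invariant, and the broken symmetry is the permutation of types.

The next question is whether two phases can coexist *in space*. On the lattice they can. Dobrushin [Dob72] constructed a rigid interface for the three-dimensional Ising model, and [BLPO79] did the same for lattice Widom–Rowlinson models. Recent progress, also on lattices, includes the absence of roughening for the Ising model in $d\ge4$ [JL26] and rigidity results for sloped height functions [AGP26]. For the continuum model the published results are planar and negative: in $\mathbb R^2$ every Gibbs measure is translation invariant [Geo99, Theorem 4.5], [Ric06]. Right after stating this for $C^2$ potentials, Georgii records the existence of non-translation-invariant Gibbs measures in higher dimensions as an open problem. Capillary wave theory [BLS65] predicts that they exist precisely when $d\ge4$.

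In this paper we construct them in every dimension $d\ge4$, for the two-type model with a radial $C^2$ repulsion and large activity.

### 1.2 Remarks on continuum interfaces

On a lattice a step in a flat interface costs energy proportional to its length, and this drives Dobrushin's argument. In the continuum there are no steps. The height $h$ is a massless field with an implicit effective interaction, for which neither convexity nor reflection positivity is available.

We use rotation invariance instead. For a function $\eta$ on $\mathbb R^{d-1}$, the vector field $(-x_d\nabla\eta,\eta)$ lifts the horizontal plane by $\eta$, and its strain is $-x_d\nabla^2\eta$. If the interface is a gently sloping graph under tension $\sigma$, the stress tested against this strain is about $\sigma\int h\Delta\eta$. When $\eta$ is a Green function, integration by parts then bounds the variance of $h$ by a quantity that is finite exactly for $d-1\ge3$. We justify this picture at the scale of a hypothetical diverging width, and obtain a contradiction.

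Several ingredients are borrowed. Integration by parts along a vector field goes back to Mermin [Mer68]. Sum rules linking Euclidean invariance to surface tension appear in [TZ72, Wer76], and the vector field is that of Kirchhoff's plate theory. The density estimates follow De Giorgi's argument, a version of which is used in the Wulff construction [BIV00]. Surface tension is treated as in [MMR92, CCK95], and the view of the stress as a varifold is modelled on [All72].

### 1.3 Setup

Let $d\ge4$ and $m=d-1$, and write $x=(x',x_d)$. A configuration is a pair $\omega=(\omega_+,\omega_-)$ of locally finite subsets of $\mathbb R^d$. The potential $\phi:\mathbb R^d\to[0,\infty)$ is radial, $C^2$ and compactly supported, with $\phi(0)>0$. After rescaling, $\phi(x)=0$ for $|x|\ge1/8$. The Hamiltonian in a bounded set $\Lambda$ is
$$H_\Lambda(\omega)=\sum_{x\in\omega_+,\ y\in\omega_-:\ \{x,y\}\cap\Lambda\ne\emptyset}\phi(x-y).$$
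A *Gibbs measure* at activity $z$ is a probability measure whose conditional law in each $\Lambda$, given the outside, has density proportional to $e^{-H_\Lambda}$ with respect to two independent Poisson processes of intensity $z$.

Write $\omega\le\tilde\omega$ if $\omega_+\subset\tilde\omega_+$ and $\omega_-\supset\tilde\omega_-$. There are maximal and minimal Gibbs measures $\mu^+$ and $\mu^-$ (Appendix A), both invariant under all isometries. Let
$$\mathfrak s=\sum_{x\in\omega_+}\delta_x-\sum_{x\in\omega_-}\delta_x,$$
and let $\varrho$ be its mean density under $\mu^+$. If $\mu^+\neq\mu^-$, monotone coupling gives $\varrho>0$.

A set is *frozen* to a type if the other type is forbidden in it. For $M\in\mathbb N$, the *slab model* has $\{x_d\ge M\}$ frozen to $+$ and $\{x_d<-M\}$ frozen to $-$. We write $\|\cdot\|_\Lambda$ for total variation on the events in $\Lambda$.

### 1.4 Results and remarks

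**Proposition 1.1 (Slab states).** *For all $z>0$ and $M\in\mathbb N$, the slab model has exactly one Gibbs measure $\nu_M$.*

**Theorem 1.2 (Rigid interface).** *Let $d\ge4$. There is $z_0=z_0(d,\phi)$ such that for every $z\ge z_0$ we have $\mu^+\ne\mu^-$, and the following hold.*

*(a) The sequence $(\nu_M)$ has local limit points. Each limit point $\nu$ is a Gibbs measure, invariant under all isometries that preserve $x_d$, and*
$$\|\nu-\mu^\pm\|_{\Delta(x)}\le C|x_d|^{-5/2}\qquad\text{for }\pm x_d\ge1,$$
*where $\Delta(x)$ is the ball of radius $|x_d|/100$ around $x$ and $C=C(d,\phi,z)$. In particular, $\nu$ is not invariant under any translation with a vertical component.*

*(b) For every unit vector $n$ there is an extremal Gibbs measure under which, almost surely, for all $\chi\in C_c(\mathbb R^d)$,*
$$2^{-jd}\int\chi(2^{-j}x)\,\mathfrak s(dx)\longrightarrow\varrho\int\chi(x)\,\mathrm{sign}(x\cdot n)\,dx\qquad(j\to\infty).$$
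*Hence there are uncountably many extremal Gibbs measures that are not translation invariant.*

**Remark 1.3 (Dobrushin boundary conditions).** By Proposition 1.1, $\nu_M$ is the limit of the Gibbs distributions in $[-L,L]^m\times[-M,M]$ with $+$ on top and $-$ at the bottom, whatever the lateral boundary condition. The bound in (a) is proved for $\nu_M$, uniformly in $M\ge2|x_d|$. We do not expect the exponent $5/2$ to be optimal. ◇

**Remark 1.4 (Scope).** The theorem is expected to fail for $d=3$. The proof differentiates the energy twice along deformations, so it does not cover a hard core or the Delaunay interaction of [AE17]. ◇

Section 2 develops the contour estimates. Section 3 identifies the stress of the interface and is the main technical part. Section 4 proves Proposition 1.1, using only Lemma 3.1, and then Theorem 1.2. The Appendix states the standard results that we use.

## 2. The contour method

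### 2.1 Coarse graining

A *cell* is a cube $k+[0,1)^d$, identified with $k\in\mathbb Z^d$. Cells are adjacent if their closures meet, and distances between cells use the maximum norm. For a set $X$ of cells, $\partial X$ consists of its cells adjacent to the complement. We write $B_\rho(k)$ for the cells within distance $\rho$ of $k$, and $\lambda Q$ for the concentric dilate of a cube $Q$, rounded to cells. The *size* of a box is its longest side.

Fix $r_0<1/8$ with $\phi\ge\phi(0)/2$ on the ball of radius $2r_0$. A *system* in a box $B$ is the Gibbs distribution given by the following data:

- an activity function with values in $[z/2,2z]$, common to both types;
- a bounded symmetric potential $\phi(x,y)\ge0$ between unlike particles, which vanishes for $|x-y|\ge1/4$ and is at least $\phi(0)/2$ for $|x-y|\le r_0$;
- disjoint sets $A_\pm$ of cells frozen to $\pm$, each cell of $A_\pm$ being joined to $\partial B$ by a path in $A_\pm$;
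- a one-particle factor in $[0,1]$, equal to $1$ at distance at least $1/4$ from $B^c$, which accounts for a boundary condition.

A *pure system* lives on $\mathbb R^d$, has $A_-=\emptyset$, and has a connected frozen set $A_+$ with bounded complement.

All estimates are uniform in these data, and $c,C$ depend only on $d,\phi,z$. An event is *negligible* at size $\ell$ if its probability is at most $C_N\ell^{-N}$ for every $N$. We write $\mathrm{Err}(\ell)$ for any random variable with
$$\|\mathrm{Err}(\ell)\|_p\le C_p\,\ell^{d/2}\log^d\ell\qquad\text{for all }p<\infty .$$
Since $d/2\le m-1$, such a variable is at most $\ell^{m-1/2}$ outside a negligible event.

The *core* of a cell is the concentric cube of side $1/2$. Its particles do not interact with other cells. A frozen cell has the *label* of its type. Any other cell has label $\pm$ if it contains only particles of type $\pm$ and its core is occupied, and has label $0$ otherwise. A cell of $B\setminus\partial B$ is *good of type* $\pm$ if it and all its neighbours have label $\pm$, and is *bad* otherwise. A *contour* is a component of the set of bad cells. Adjacent good cells have the same type.

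**Lemma 2.1 (Surgery).** *Let $G,W,Y$ be disjoint subsets of $B\setminus\partial B$. Assume that $W$ contains no frozen cell, that $G\cap A_-=\emptyset$, and that all neighbours of $W$ lie in $G\cup W\cup Y$. Consider the event that all cells of $G$ are bad, and that every neighbour of $G$ outside $G\cup Y$ is good, of type $-$ if it is in $W$ and of type $+$ otherwise. Its probability is at most $e^{C|Y|}\varepsilon^{|G|}$, where $\varepsilon\to0$ as $z\to\infty$.*

*Proof.* Normalise the Poisson weights so that, in each cell, the configurations of a single type have total weight $1$. Consider one cell, or two adjacent cells, and keep only the interactions inside them. We claim that the configurations in which these cells do not share a label $\pm$ have total weight $\varepsilon_1\to0$.

Cut the cells into cubes so small that cores are unions of cubes and points of touching cubes are within $r_0$. Let $\lambda$ be $z$ times the volume of a cube. Fix $\theta>0$ with $\sum_{n<\theta\lambda}(2\lambda)^n/n!\le e^{\lambda/8}$ for large $\lambda$. Call a cube full if it has at least $\theta\lambda$ particles, all of one type. Then:

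- a cube with fewer than $\theta\lambda$ particles of each type has weight at most $e^{-\lambda/4}$;
- any other cube that is not full has weight at most $2(\exp(2\lambda e^{-\theta\lambda\phi(0)/2})-1)$;
- two touching full cubes of different types have weight at most $2e^{-\theta^2\lambda^2\phi(0)/2}$.

If none of these cases occurs, all cubes are full and of one type. This proves the claim. It also shows that a cell has total weight at most $3$ for large $z$.

On the event in the lemma, each $k\in G$ not adjacent to $Y$ has label $0$ or has a neighbour in $G$ with a different label. We can choose at least $5^{-d}(|G|-3^d|Y|)$ such cells $k$ with disjoint sets $B_1(k)$. After dropping the other interactions, the configurations in $G\cup Y$ therefore have weight at most $e^{C|Y|}\varepsilon^{|G|}$, with $\varepsilon=3(3^d\varepsilon_1)^{5^{-d}}$.

Now exchange the types in $W$, empty $Y$, and fill $G$ with arbitrary $+$ particles. This creates no interaction, is injective on the configurations off $G\cup Y$, and preserves their weight. The new content of $G\cup Y$ has weight at least $e^{-2z|Y|}$. Comparing the two weights gives the bound. ∎

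We fix $z_0$ so that $4^{3^d}\varepsilon\le e^{-4}$ and $e^{z2^{-d-1}}\ge2$ for all $z\ge z_0$.

### 2.2 Pure phases

**Lemma 2.2 (Peierls bound).** *The probability that a given cell lies in, or is enclosed by, a contour that has at least $n\ge1$ cells and is not adjacent to $\partial B$ is at most $e^{-2n}$.*

*Proof.* By (B1), each component of the complement of such a contour $G$ meets the neighbours of $G$ in good cells of a single type. Suppose the exterior type is $+$; the other case is symmetric. Let $W$ be the union of the interior components of type $-$. Frozen cells are joined to $\partial B$ through frozen cells of their own type. Hence $G$ and its interior miss $A_-$, and $W$ misses $A_+$. Apply Lemma 2.1 with $Y=\emptyset$. By (B3) there are at most $g\,4^{3^dg}$ pairs $(G,W)$ with $|G|=g$, and $\sum_{g\ge n}2ge^{-4g}\le e^{-2n}$. ∎

In a pure system, a cell that is neither in nor enclosed by a contour is joined to infinity through good cells, by (B1). It is therefore good of type $+$. So a connected set containing no good cell of type $+$ lies in a single contour together with its interior. In particular, a given cell has label $+$ with probability above $1/2$. Since $\mu^+$ is a limit of pure systems, $\mu^+\ne\mu^-$.

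We use the following *exploration* twice. Given a set $X$ of cells, let $K$ consist of $X$, the cells joined to $X$ by paths of cells containing $-$ particles, and all their neighbours. The event that $K$ takes a given value depends only on the $-$ particles in $K$, and $\partial K$ contains none of these. Hence, given $K$ and these particles, the configuration off $K$ is distributed as if $K$ were frozen to $+$.

An *observable at $k$* is a sum of uniformly bounded terms, attached to the particles in $B_1(k)$ and to the unlike pairs there at distance less than $1/4$. By Poisson domination it has bounded moments of every order.

**Lemma 2.3 (Mixing).** *Let $\mathbb P,\mathbb P'$ be pure systems with the same activity and potential, whose frozen sets agree on $B_\rho(k)$. Let $f_l$ be an observable at $l$, for each $l$.*

*(a) $\|\mathbb P-\mathbb P'\|_{B_{\rho/2}(k)}+|\mathbb Ef_k-\mathbb E'f_k|\le Ce^{-c\rho}$.*

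*(b) $|\mathrm{Cov}(f_k,f_l)|\le Ce^{-c|k-l|}$ and $|\mathrm{Cov}(f_k,f_l)-\mathrm{Cov}'(f_k,f_l)|\le Ce^{-c(\rho+|k-l|)}$.*

*(c) $\sum_{l\in S}(f_l-\mathbb Ef_l)=\mathrm{Err}(\ell)$ if $S$ lies in a box of size $\ell$.*

*Proof.* Let $\mathbb P^*$ be obtained from $\mathbb P$ by also freezing $B_{\rho-1}(k)^c$. Let $\mathcal F$ be generated by the configuration outside $B_\rho(k)$. By Appendix A, $\mathbb P(\cdot|\mathcal F)\preceq\mathbb P^*$ on $B_\rho(k)$.

Now explore from $X=B_\rho(k)^c$. By Lemma 2.2, $K$ misses $D=B_{\rho/2}(k)$ except with probability $Ce^{-c\rho}$. When it does, the conditional law on $D$ dominates $\mathbb P^*$. Thus $\mathbb E^*\mathfrak s(D)-\mathbb E\mathfrak s(D)\le Ce^{-c\rho}$. In a monotone coupling this difference is the expected number of discrepancies in $D$, so
$$\mathbb E\,\|\mathbb P(\cdot|\mathcal F)-\mathbb P^*\|_D\le Ce^{-c\rho}.\tag{2.1}$$
The law $\mathbb P^*$ depends only on the frozen cells in $B_\rho(k)$. With Hölder's inequality this gives (a) and the first bound in (b). It also gives the second bound in (b) when $|k-l|\le\rho/4$; otherwise that bound follows from the first.

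For (c), take $\rho=\lceil\log^2\ell\rceil$ and split $S$ into residue classes modulo $3\rho$. Within a class, the $f_l$ are independent given the outside of the cubes $B_\rho(l)$. By (2.1), their conditional means are within $C_pe^{-c_p\rho}$ of their means in $L^p$. By the Marcinkiewicz–Zygmund inequality, each of the $(3\rho)^d$ classes contributes at most $C_p(\ell/\rho)^{d/2}$. ∎

For a system in $B$, the *interface* $\Gamma_B$ consists of $\partial B$ and the bad cells joined to it by paths of bad cells. If $D$ is a component of $B\setminus\Gamma_B$, then by (B1) $\partial D$ is a connected set of good cells, so it has one type. Set $u_B$ equal to this type on $D$, and $u_B=0$ on $\Gamma_B$. Frozen cells in $D$ have the type of $D$.

Let $\mathcal G_B$ be generated by $u_B$ and the configuration in $\Gamma_B\cup B^c$. With $N_l$ the number of particles in the cell $l$, put
$$\Xi_k=e^{-c\,\mathrm{dist}(k,\Gamma_B)}+\sum_{l\in\Gamma_B\cap B_1(k)}N_l^2 .$$

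**Lemma 2.4 (Conditioning on the interface).** *Let $B$ have size $\ell$. Let $\mathbb P^+$ be a pure system with the same activity and potential, whose frozen set agrees with $A_+\cup A_-$ on $B\setminus\partial B$. Let $S\subset B\setminus\partial B$, and let $S^*$ be the set of cells within $\sqrt\ell$ of $S$.*

*(a) If the observables $f_k$, $k\in S$, are invariant under exchange of types, then*
$$|\mathbb E[f_k|\mathcal G_B]-\mathbb E^+f_k|+\sum_{l\in S}|\mathrm{Cov}(f_k,f_l|\mathcal G_B)-\mathrm{Cov}^+(f_k,f_l)|\le C\,\Xi_k.$$
*If $f_k$ changes sign under exchange of types, then $|\mathbb E[f_k|\mathcal G_B]-u_B(k)\mathbb E^+f_k|\le C\,\Xi_k$.*

*(b) In both cases, $\sum_{k\in S}(f_k-\mathbb E[f_k|\mathcal G_B])=\mathrm{Err}(\ell)$.*

*(c) $\sum_{k\in S}\Xi_k\le C|\Gamma_B\cap S^*|+\mathrm{Err}(\ell)$.*

*Proof.* Prescribing $u_B$ imposes conditions on the labels in $\Gamma_B$. Outside $\Gamma_B$, it requires only that cells within distance $2$ of $\Gamma_B$ have label $u_B$. No interaction then crosses the boundary of $\Gamma_B$.

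Condition on $\mathcal G_B$ and exchange the types on $\{u_B=-1\}$. The configuration off $\Gamma_B$ is then that of the pure system whose frozen set consists of $B^c$, $A_+\cup A_-$ and the cells within distance $2$ of $\Gamma_B$. Some cores in the latter cells are conditioned to be occupied, but these cores are independent of everything else. Each $f_k$ is the sum of a $\mathcal G_B$-measurable term, bounded by $C\Xi_k$, and an observable of this system. So (a) and (b) follow from Lemma 2.3.

For (c), condition on the label of a cell $l$ and on the configuration outside it. The normalising constant is at least $1$: use the empty configuration if the label is $0$ or the cell is frozen, and configurations in the core otherwise. So $N_l=n$ has conditional probability at most $(4z)^n/n!$. Given all labels, the $N_l$ are therefore dominated by i.i.d. variables with all moments finite. Since $\Gamma_B$ is a function of the labels, (c) follows. ∎

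### 2.3 Geometry of the interface

From now on $\mathbb P$ is the slab state unless stated otherwise. A cube $B$ of size $\ell$ is *admissible* in either of two cases:

- it is made of standard cells and $\ell\le M^{3/2}$;
- it is made of the cells of a rotated and shifted partition, and $2B\subset\{|x_d|<M\}$.

In both cases the conditional law in $B$ is a system for the partition in question.

**Lemma 2.5 (Density estimates).** *Let $B$ be admissible. Outside a negligible event, the following hold for all $B_\rho(k)\subset B\setminus\partial B$ with $\rho\ge\sqrt\ell$.*

*(i) $|\Gamma_B\cap B_\rho(k)|\le C\rho^m$.*

*(ii) If $k\in\Gamma_B$, each of the sets $\{u_B=\pm1\}$ has at least $c\rho^d$ cells in $B_\rho(k)$.*

*Proof.* Let $\kappa=\lceil\log^2\ell\rceil$. Consider $B_\rho=B_\rho(k)$ with $\rho\ge\kappa$ and $B_\rho\cap A_-=\emptyset$. Let $n(\rho)$ and $\gamma(\rho)$ count the cells of $\partial B_\rho$ with $u_B\ne1$ and with $u_B=0$, respectively. Let $Y$ be the set of cells joined to a cell with $u_B\neq1$ by a path in $\partial B_\rho$ of length at most $\kappa$. Since $u_B$ cannot pass from $1$ to $-1$ without vanishing,
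$$|Y|\le n(\rho)+C\kappa^d\gamma(\rho).$$

The event of Lemma 2.1 holds with $G=\Gamma_B\cap B_{\rho-1}$ and $W=\{u_B=-1\}\cap B_{\rho-1}$. Components of $Y$ have at least $\kappa$ cells, so there are at most $C^y$ choices of $Y$ with $|Y|=y$. Every component of $G$ is adjacent to $Y$, and $W$ is determined by its cells adjacent to $G\cup Y$. So, given $Y$, there are at most $4^{3^d(g+y)}$ pairs $(G,W)$ with $|G|=g$. Summing the bound of Lemma 2.1 shows that, outside a negligible event, all these cubes satisfy
$$|\Gamma_B\cap B_{\rho-1}|\le C|Y|+\kappa .\tag{2.2}$$

As $|Y|\le C\rho^m$, this gives (i) for cubes missing $A_-$, and by symmetry for cubes missing $A_+$. If a cube meets both, cover its part in $\{|x_d|\le M+2\}$ by $C(\rho/M)^m$ cubes of radius $\lfloor M/4\rfloor$.

By symmetry it suffices to prove (ii) for $\{u_B=-1\}$. This is clear if $B_{\rho/2}$ meets $A_-$. Otherwise, for $r\le\rho/2$, put
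$$V(r)=|\{u_B\ne1\}\cap B_r|+\kappa^d|\Gamma_B\cap B_r|,\qquad D(r)=V(r)-V(r-1)=n(r)+\kappa^d\gamma(r).$$
The boundary of $\{u_B\ne1\}\cap B_{r-1}$ has at most $|\Gamma_B\cap B_{r-1}|+3^dn(r)$ cells. By (2.2) and (B2),
$$V(r-1)\le C(D(r)+\kappa)^{d/m}+C\kappa^d(D(r)+\kappa).$$
Since $\Gamma_B$ joins $k$ to $\partial B$, we have $V(r)\ge r$. For $r>\kappa^{2d^2}$ and large $\ell$, the last display therefore forces $D(r)\ge cV(r-1)^{m/d}$. So $V^{1/d}$ grows by at least $c$ at each step, and $V(\lfloor\rho/2\rfloor)\ge c\rho^d$. By (i), $\Gamma_B$ contributes only $o(\rho^d)$ to this. ∎

For the standard partition we also define an interface in infinite volume. Let $\Gamma$ be the union of the infinite contours, and put $u=0$ on $\Gamma$. For $k\notin\Gamma$, let $u(k)$ be the exterior type of the outermost finite contour that contains or encloses $k$, or the type of $k$ if there is none. Lemma 2.2 shows that $u$ is well defined.

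If all finite contours that meet or enclose cells of $B$ have fewer than $\sqrt\ell/4$ cells, then $u=u_B$ at distance at least $\sqrt\ell$ from $\partial B$. This fails only on a negligible event. We regard $u$ and $u_B$ as functions on $\mathbb R^d$.

## 3. Stress of the interface

We show that at large scales the stress, measured relative to the pure phase, is that of a soap film. We first treat flat pieces by comparing free energies under affine deformations. The general case then follows by blow-up.

### 3.1 Notation and force balance

The *stress* is the random measure
$$T=\sum_{x\in\omega_+\cup\omega_-}I\,\delta_x-\sum_{x\in\omega_+,\,y\in\omega_-}(x-y)\otimes\nabla\phi(x-y)\int_0^1\delta_{y+\theta(x-y)}\,d\theta .$$
It is invariant under exchange of types. Its values are symmetric matrices, because $\phi$ is radial. For a vector field $v$,
$$T(\nabla v):=\int\nabla v:dT=\sum_x\operatorname{div}v(x)-\sum_{x\in\omega_+,\,y\in\omega_-}(v(x)-v(y))\cdot\nabla\phi(x-y).$$

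Let $\Phi_\pm(y)=\sum_{x\in\omega_\mp}\phi(x-y)$. Let $\mu_M^+$ be the limit of the pure systems with frozen sets $\{|x_d|\ge M\}\cup B^c$ as $B\uparrow\mathbb R^d$. It dominates the slab state. Put $\widehat T=T-\mu^+_M(T)$.

**Lemma 3.1 (Force balance).** *Consider any Gibbs measure of the slab model and a compactly supported $C^1$ vector field $v$. Let $F=1$ and $\partial_vF=0$, or let $F=\mathfrak s(\chi)$ and $\partial_vF=\mathfrak s(v\cdot\nabla\chi)$ with $\chi\in C_c^1(\{|x_d|<M\})$. Then*
$$\mathbb E[\partial_vF+F\,T(\nabla v)]=z\!\int\! v_d(x',M)\,\mathbb E[Fe^{-\Phi_-(x',M)}]\,dx'-z\!\int\! v_d(x',-M)\,\mathbb E[Fe^{-\Phi_+(x',-M)}]\,dx'.$$
*The same holds for $\mu_M^+$ if $F=1$ and $v$ vanishes on $\{x_d\le0\}$.*

*Proof.* Group the terms on the left according to the particle at which $v$ is evaluated. By (A1), the $-$ particles contribute
$$z\int_{\{y_d<M\}}\operatorname{div}_y\big(v(y)\,\mathbb E[F(\omega_+,\omega_-\cup y)\,e^{-\Phi_-(y)}]\big)\,dy.$$
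Apply the divergence theorem, and treat the $+$ particles in the same way. ∎

**Lemma 3.2 (Local bounds).** *Let $B=4Q$ be admissible of size $\ell$. Let $|\chi|\le1$ be supported in $Q$, and let $S^*$ be the set of cells within $2\sqrt\ell$ of its support. Then*
$$|\widehat T(\chi)|\le C|\Gamma_B\cap S^*|+\mathrm{Err}(\ell)\le C\ell^m\mathbf 1\{\Gamma_B\cap2Q\ne\emptyset\}+\mathrm{Err}(\ell).\tag{3.1}$$
*The same bounds hold for $|\mathfrak s(\chi)-\varrho\int\chi u_B|$ if $S^*$ contains no frozen cell. For standard cells, $\Gamma_B$ and $u_B$ may be replaced by $\Gamma$ and $u$. Moreover,*
$$|\mathbb E[\widehat T(\chi)|\mathcal G_B]|\le Ce^{-c\ell}\quad\text{on }\{\Gamma_B\cap2Q=\emptyset\}.\tag{3.2}$$

*Proof.* Split $\chi$ along cells and apply Lemmas 2.4 and 2.5(i). Negligible events are absorbed in $\mathrm{Err}(\ell)$. By Lemma 2.3(a), $\mu_M^+$ is exponentially close to $\mu^+$ away from the frozen sets. Since $\mu^+$ does not depend on the partition, this also covers rotated cells. ∎

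### 3.2 Surface tension

Suppose particles are allowed only in a bounded container, which has parts frozen to $+$ and to $-$. Let $Z^{+-}$ be its partition function, and let $Z^{++}$ be the one obtained by freezing both parts to $+$. Put $R=Z^{+-}/Z^{++}$.

*The ratio $R$ decreases when a frozen part grows.* Indeed, freezing an additional set to $+$ multiplies each partition function by the probability that this set has no $-$ particle. By Appendix A, that probability is larger for $++$ than for $+-$. For the other frozen part, use $Z^{++}=Z^{--}$.

**Lemma 3.3 (Surface tension).** *There are numbers $\sigma_h$ decreasing to some $\sigma>0$ as $h\to\infty$, with the following property. Let $A$ be a matrix near $I$, let $U=[-r,r]^m$, and let $b-a\ge1$. Take the container $A(U\times[a-1,b+1])$, with the top layer $A(U\times[b,b+1])$ frozen to $+$ and the bottom layer $A(U\times[a-1,a])$ frozen to $-$. If $h$ is the distance between the hyperplanes bounding its free part, then*
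$$-\log R=\sigma_h\,\mathcal H^m(A(U\times\{0\}))+O((b-a)r^{m-1}).$$

*Proof.* Forbidding all particles in a set of volume $V$ changes $\log Z$ by $O(V)$. An empty corridor of width $1$ makes $Z$ factorise. Hence, for fixed $h$, the ratio of $-\log R$ to the base area has a limit $\sigma_h$ for large bases. The limit does not depend on the shape of the base or the slant of the sides, and by isotropy it does not depend on the orientation. Frozen particles farther than $1/4$ from the free part cancel in $R$. Tiling a large container by copies of the given one yields the stated error. Monotonicity of $R$ shows that $\sigma_h$ decreases.

For positivity, let $h$ be an integer. Consider the pure system with free region $U\times[-h,h+1]$, and let $L=U\times[0,1)$. Then
$$\frac{\mathbb P(\text{no }+\text{ in }L)}{\mathbb P(\text{no }-\text{ in }L)}=e^{-2\sigma_h|U|+O(hr^{m-1})}.$$
On the event in the numerator, $L$ lies in a single contour together with its interior. That contour meets every vertical line through $L$. So the numerator is at most $e^{-2|U|}$ by Lemma 2.2. The denominator is at least $(1-e^{-2})^{|U|}$ by positive association. Thus $\sigma_h\ge1/2$. ∎

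### 3.3 Flat pieces

Let $\Pi_n=I-n\otimes n$, and write $\Pi=\Pi_{e_d}$.

**Proposition 3.4 (Stress of a flat piece).** *For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $Q$ be a cube of side $2r$ and centre $y$, with $B=4Q$ admissible. Let $n$ be a normal to one of its faces, with $n=e_d$ unless $2B\subset\{|x_d|<M\}$. Outside an event that is negligible in $r$,*
$$\int_{2Q}|u_B-\mathrm{sign}((x-y)\cdot n)|\,dx\le\delta r^d\quad\text{implies}\quad|\widehat T(Q)+\sigma(2r)^m\Pi_n|\le\epsilon r^m .$$

*Proof.* Choose coordinates with $Q=[-r,r]^d$ and $n=e_d$, and put $U=[-r,r]^m$. In this proof $C$ does not depend on $\delta$, except in bounds that tend to $0$ with $r$.

**Step 1: The interface is thin.** Let $H=\lceil C_1\delta^{1/d}r\rceil$ with $C_1$ large, and let
$$V=[-r-H,r+H]^m\times[-6H,6H].$$
Let $\mathcal T$ be the event that the hypothesis holds, that the estimates of Lemma 2.5 hold, and that no contour in $B\setminus\Gamma_B$ has more than $r^{1/3}$ cells. The last two conditions fail only on a negligible event.

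On $\mathcal T$, Lemma 2.5(ii) gives $u_B=\mathrm{sign}\,x_d$ on $\frac32Q\cap\{|x_d|\ge H\}$. In particular we may assume that $A_+\subset\{x_d\ge-2H\}$ and $A_-\subset\{x_d\le2H\}$. Let $\chi_0$ be the indicator of $U\times[-2H,2H]$. By (3.1), it suffices to prove the conclusion with $\widehat T(\chi_0)$ in place of $\widehat T(Q)$.

**Step 2: Freezing.** Condition on the outside of $V$. Explore the $-$ particles in $V$ from $X=V\cap\{x_d\ge5H\}$, obtaining a set $K_+$. Explore the $+$ particles from $V\cap\{x_d\le-5H\}$, obtaining $K_-$. On $\mathcal T$ we have $K_\pm\subset\{\pm x_d\ge4H\}$.

Condition on such an outcome. Off $K_+\cup K_-$, the configuration is distributed as in the system $\mathsf S$ in $V$ with frozen sets $A_\pm\cup K_\pm$ and the given lateral boundary condition. A cell that is bad for $\mathsf S$ is also bad for the original labels, because $\partial K_\pm$ contains no particle of type $\mp$.

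Let $\chi$ be the indicator of $U\times[-5H,5H]$, and let $S$ be the set of cells within distance $1$ of its support. On $\mathcal T$, the interface $\Gamma_V$ of $\mathsf S$ satisfies
$$\Gamma_V\cap S^*\subset\{|x_d|\le H+1\},\qquad|\Gamma_V\cap S^*|\le Cr^m .\tag{3.3}$$
Indeed, a cell of $\Gamma_V\cap S^*$ starts a bad path of length at least $H/2$, so it belongs to $\Gamma_B$.

Both (3.3) and $T(\chi_0)$ are determined by the configuration off $K_+\cup K_-$. It remains to show that, under $\mathsf S$, (3.3) implies the conclusion outside a negligible event. Let $\mathbb E$ now refer to $\mathsf S$. Let $\mathbb E^+$ refer to the pure system whose frozen set consists of $V^c$, $\partial V$ and the frozen cells of $\mathsf S$.

**Step 3: Deformation.** Fix a matrix $J$ of norm at most $1$. For small $|t|$, replace the activity and the potential by
$$z\det(I+t\chi(x)J),\qquad\phi\big((I+t\bar\chi(x,y)J)(x-y)\big),$$
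where $\bar\chi(x,y)$ is the average of $\chi$ on the segment from $x$ to $y$. These are again data of a system, and the labels do not depend on $t$. Let $e^{L_t}$ be the factor by which the weight of a configuration changes, and put
$$\Psi(t)=\log\mathbb E[e^{L_t}|\mathcal G_V]-\log\mathbb E^+[e^{L_t}].$$
Then $\Psi(0)=0$ and
$$\Psi'(0)=J:\big(\mathbb E[T(\chi)|\mathcal G_V]-\mathbb E^+T(\chi)\big).$$

The second derivative of each logarithm is the mean of $\partial_t^2L_t$ plus the variance of $\partial_tL_t$, taken in the corresponding deformed system. Both derivatives of $L_t$ are sums of exchange-invariant observables at cells of $S$. Lemma 2.4(a) therefore gives $|\Psi''(t)|\le C\sum_{k\in S}\Xi_k$. By Lemma 2.4(c), on (3.3) and outside a negligible event,
$$|\Psi(t)-t\Psi'(0)|\le Ct^2r^m .\tag{3.4}$$

**Step 4: Free energy.** The quantity $\mathbb Ee^{\Psi(t)}$ is a ratio of four partition functions. In each of them, empty a corridor of width $4$ around the vertical sides of $U\times[-6H,6H]$. This costs a factor $e^{O(Hr^{m-1})}$. The parts outside the corridor do not depend on $t$ and cancel. So
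$$\log\mathbb Ee^{\Psi(t)}=\log R_t-\log R_0+O(Hr^{m-1}),$$
where $R_t$ is the ratio of Section 3.2 for the inner part.

After the change of variables $x\mapsto(I+tJ)x$, the inner part is a container for the undeformed model. Its free region lies between two flat layers, each of thickness between $\min(H,M)$ and $11H$. We apply monotonicity of $R$ and Lemma 3.3. The base area is multiplied by $1+t\operatorname{tr}(\Pi J)+O(t^2)$. Hence
$$\log\mathbb Ee^{\Psi(t)}=-t\sigma|U|\operatorname{tr}(\Pi J)+O(t^2r^m+Hr^{m-1})+o(r^m).$$

Take $t=\pm(H/r)^{1/2}$. By Markov's inequality, outside a negligible event,
$$\Psi(t)\le-t\sigma|U|\operatorname{tr}(\Pi J)+Ct^2r^m$$
for both signs. Together with (3.4), this gives
$$|\Psi'(0)+\sigma|U|\operatorname{tr}(\Pi J)|\le C(H/r)^{1/2}r^m .$$

Finally, on (3.3), Lemma 2.4(a) shows that $\chi-\chi_0$ contributes $o(1)$ to $\Psi'(0)$. By Lemma 2.3(a), $\mathbb E^+T(\chi_0)=\mu_M^+(T(\chi_0))+o(1)$. By Lemma 2.4(b), $T(\chi_0)-\mathbb E[T(\chi_0)|\mathcal G_V]=\mathrm{Err}(r)$. Thus $\Psi'(0)=J:\widehat T(\chi_0)+\mathrm{Err}(r)$. Let $J$ run through the matrix units and take $\delta$ small. ∎

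### 3.4 Scaling limit

For $s\ge1$, put $u_s(x)=u(sx)$ and $\tau_s(\chi)=s^{-m}\widehat T(\chi(\cdot/s))$.

**Theorem 3.5 (Stress of the interface).** *Let $s\to\infty$ along a sequence, with $M\ge s$. Let $\mathcal B$ be events with $\nu_M(\mathcal B)\ge s^{-3}$. Under $\nu_M(\cdot|\mathcal B)$, along a subsequence and on a suitable probability space, $u_s\to u_\infty$ in $L^1_{\rm loc}$ almost surely, and $\tau_s(\chi)\to\tau(\chi)$ in probability for each $\chi\in C_c(\mathbb R^d)$. Almost surely:*

*(i) $u_\infty$ takes the values $\pm1$, and $E=\{u_\infty=1\}$ has locally finite perimeter. If $u_\infty$ is constant near a compact set, then $u_s$ equals that constant on the set for large $s$.*

*(ii) $\tau=-\sigma\,\Pi_{n(x)}\,\mathcal H^m|_{\partial^*E}$, where $n(x)$ is the inner normal of $E$.*

*(iii) If $u_\infty$ depends only on $x_d$ and equals $\mathrm{sign}\,x_d$ for large $|x_d|$, then it has exactly one jump.*

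*Proof.* Negligible events remain negligible after conditioning on $\mathcal B$. Put $\Theta_s=s^{-m}\sum_{k\in\Gamma}\delta_{k/s}$. By Lemma 2.5(i) and (3.1), the measures $\Theta_s$, the variations of $u_s$ and the variables $\tau_s(\chi)$ are tight.

Fix a countable dense family of test functions. Fix also a countable dense family of cubes, containing a dense set of axis-parallel ones; at scale $s$, cubes are rounded to cells. By Skorokhod's theorem and a further subsequence, we may assume that all the corresponding quantities converge almost surely. We may also assume that each estimate used below holds for all large $s$. Let $\Theta=\lim\Theta_s$. By (3.1), $\tau$ extends to a measure with $|\tau|\le C\Theta$, and
$$|\lim\tau_s(Q)-\tau(Q)|\le C\Theta(\partial Q)\tag{3.5}$$
for each cube $Q$ of the family.

Lemma 2.5 passes to the limit. Balls of radius $\rho$ have $\Theta$-measure at most $C\rho^m$. Around every limit point of $\Gamma/s$, both $E$ and $E^c$ fill a positive fraction of every ball. This proves (i). By Appendix C it also gives $\Theta\le C\mathcal H^m|_{\partial^*E}$. Thus $\tau=A(x)\,\mathcal H^m|_{\partial^*E}$ for some matrix function $A$.

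Let $x\in\partial^*E$ be a Lebesgue point of $A$. Choose cubes $Q_j$ of the family with sides $2r_j\to0$, centres $x+o(r_j)$, and a face normal tending to $n(x)$. If $x$ lies on one of the limiting walls $x_d=\pm\lim M/s$, then $n(x)=e_d$, and we choose axis-parallel cubes. By De Giorgi's theorem,
$$\tau(Q_j)/(2r_j)^m\to A(x),\qquad\Theta(\partial Q_j)=o(r_j^m),$$
and $E$ is asymptotically a half-space in $2Q_j$.

So for any $\delta$, the hypothesis of Proposition 3.4 holds for $sQ_j$ when $j$ and then $s$ are large. For a rotated partition we must replace $u$ by $u_B$. This is allowed because the hypothesis is linear in $u_B\in\{0,\pm1\}$, and by Lemma 3.2 both $\varrho u$ and $\varrho u_B$ approximate $\mathfrak s$. Proposition 3.4 and (3.5) now give $A(x)=-\sigma\Pi_{n(x)}$, which is (ii).

In (iii), let $N$ be the number of jumps. For a large axis-parallel cube $Q$ of side $2r$ centred at $0$, (ii) gives $\tau(Q)=-N\sigma(2r)^m\Pi$, and $\Theta(\partial Q)=0$. The hypothesis of Proposition 3.4 holds for any given $\delta$ once $r$ is large. Since $\sigma>0$, we get $N=1$. ∎

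## 4. Proofs

### 4.1 Uniqueness in the slab

Let $\overline\nu\succeq\underline\nu$ be the maximal and minimal Gibbs measures of the slab model. Both are invariant under horizontal translations. For either of them, put
$$p_-=\mathbb Ee^{-\Phi_-(0,M)},\qquad p_+=\mathbb Ee^{-\Phi_+(0,-M)}.$$

Apply Lemma 3.1 with $F=1$ and $v=\psi(x')g(x_d)e_d$, where $\int\psi=1$ and $g=1$ on $[-M-2,M+2]$. The terms containing $\nabla\psi$ have mean zero by horizontal invariance. The terms containing $g'$ involve only free Poisson particles, and their mean is $z\int g'=0$. Hence $p_-=p_+$. As $p_-$ is decreasing and $p_+$ is increasing in the measure,
$$p_-(\overline\nu)\le p_-(\underline\nu)=p_+(\underline\nu)\le p_+(\overline\nu)=p_-(\overline\nu).$$
So equality holds throughout. In a monotone coupling, the $+$ particles therefore agree within distance $r_0$ of the top wall.

By (A1), the intensity of type $\pm$ is $z\mathbb Ee^{-\Phi_\pm}$ wherever that type is allowed. Suppose one type agrees almost surely in a horizontal layer where it is allowed. Then its two intensities agree there, so the other type agrees within distance $r_0$ of the layer. After finitely many steps both types agree in the slab. The intensities in the frozen sets then agree as well, so $\overline\nu=\underline\nu$. This proves Proposition 1.1. ∎

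It follows that $\nu_M$ is positively associated and ergodic under horizontal translations. It is invariant under the isometries preserving $x_d$, and under $x_d\mapsto-x_d$ combined with exchange of types.

### 4.2 The height of the interface

**Proposition 4.1 (Height bound).** *The numbers $a_M=\max_{t\in\mathbb N}t^{5/2}\,\nu_M(u(te_d)\ne1)$ are bounded in $M$.*

*Proof.* Suppose that $a=a_M\to\infty$ along a sequence. Let $s$ be a maximiser, and put
$$\beta=\mathbb P(u(se_d)\ne1)=as^{-5/2}.$$
Then $s\to\infty$, $s\le M$ and $s^{-5/2}\le\beta\le1$.

**Step 1: Hitting probabilities.** For each $L$ and all $t\ge1$,
$$\mathbb P\big(u\ne\mathrm{sign}\,x_d\text{ somewhere in }[-Lt,Lt]^m\times\{t\le|x_d|\le Lt\}\big)\le C_L\,at^{-5/2}.\tag{4.1}$$
Indeed, by Lemma 2.5(ii), outside a negligible event such an occurrence produces $ct^d$ nearby cells of the wrong sign at heights $|x_d|\geq t/2$. Markov's inequality, horizontal invariance and the definition of $a$ give (4.1). Only $a\ge1$ is used here.

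Note also that, conditionally on any event of probability at least $\beta$, the variable $s^{-m}\mathrm{Err}(s)$ tends to $0$ in $L^4$. By (3.1), $\tau_s(\chi)$ is then bounded in $L^4$.

**Step 2: The limit is flat.** We claim that if $\mathbb P(\mathcal B)\ge\beta$, then every limit in Theorem 3.5 has the form
$$u_\infty=\mathrm{sign}(x_d-h),\qquad\tau=-\sigma\Pi\,\mathcal H^m|_{\{x_d=h\}},\tag{4.2}$$
for a random $h\in\mathbb R$.

Let $\chi=\psi(x')\theta(x_d)$, with $\psi,\theta\ge0$ smooth, be supported in a cube $Q$ such that $4Q$ is at positive distance above $\{x_d=0\}$. Apply Lemma 3.1, with $F=1$, to
$$v=\psi(x'/s)\Big(\int_0^{x_d}\theta(y/s)\,dy\Big)e_d,$$
cut off far above the slab. Do this for $\nu_M$ and for $\mu_M^+$, and subtract. The horizontal derivatives of $v$ contribute zero mean, and the cut-off terms cancel. The difference of the wall terms is nonnegative, because $\nu_M\preceq\mu_M^+$. Hence $\xi_s=\tau_s(\chi)_{dd}$ satisfies $\mathbb E\xi_s\ge0$.

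Let $Q_s$ be the image of $Q$ under $x\mapsto sx$, and let $\mathcal E=\{\Gamma_{4Q_s}\cap2Q_s\ne\emptyset\}$. By (4.1), $\mathbb P(\mathcal E)\le C_Q\beta$. By (3.2),
$$\mathbb E[\xi_s;\mathcal E]\ge-o(\beta).$$
On the other hand, apply Theorem 3.5 to $\mathcal E\cup\{u(se_d)\ne1\}$. Every limit of $\xi_s$ equals $-\sigma\int_{\partial^*E}\chi\,(1-n_d^2)$, which is nonpositive. So $\mathbb E[\max(\xi_s,0);\mathcal E]=o(\beta)$, and therefore $\mathbb E[|\xi_s|;\mathcal E]=o(\beta)$. Off $\mathcal E$, (3.1) shows that $\xi_s$ is small outside a negligible event.

Thus $\xi_s\to0$ in probability conditionally on $\mathcal B$. By Theorem 3.5(ii), the normal of $E$ is vertical almost everywhere in $\{x_d>0\}$. By symmetry this holds in $\{x_d<0\}$, and it holds automatically on $\{x_d=0\}$. So $u_\infty$ depends only on $x_d$. By (4.1) with $t=2^js$ and the Borel–Cantelli lemma, $u_\infty=\mathrm{sign}\,x_d$ for large $|x_d|$. Theorem 3.5(iii) now gives (4.2).

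**Step 3: Bending.** Fix an even smooth probability density $\psi$ on $\mathbb R^m$, supported in $[-1,1]^m$, and put $\psi_s=s^{-m}\psi(\cdot/s)$. Fix an even smooth function $f\ge0$, not identically zero and supported in $\{1/4\le|y|\le1/2\}$. Define the stationary field
$$F(y)=\int\psi_s(x'-y)f(x_d/s)\,\mathfrak s(dx),\qquad y\in\mathbb R^m,$$
and write $F=F(0)$. This is an increasing function of $\omega$, and it has mean zero by symmetry.

Off an event of the form (4.1) at scale $s$, Lemma 3.2 gives $F=s^{-m}\mathrm{Err}(s)$. In general, $|F|\le Cs+s^{-m}\mathrm{Err}(s)$. Since $s\beta^{3/4}\ge s^{-7/8}$, we obtain
$$\|F\|_p\le C_p\,s\beta^{1/p}\qquad(p\ge4/3).\tag{4.3}$$

For $\lambda>0$, let $g_\lambda$ be the Green function of $\lambda-\Delta$ on $\mathbb R^m$. Put
$$\eta=g_\lambda*\psi_s*\psi_s\ge0,\qquad v=(-x_d\nabla\eta,\ \eta).$$
Since $m\ge3$, we have $\eta\le Cs^{2-m}$ and $|\nabla\eta|\le Cs^{1-m}$, uniformly in $\lambda$. Consequently $|\mathbb E\,\partial_vF|\le Cs^{2-m}\le C/s$.

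Lemma 3.1 applies to $v$ after a vertical cut-off, since $\eta$ decays exponentially. The cut-off is immaterial, because particles with $|x_d|>M+1$ are independent of $F$. Both wall terms are nonpositive, by positive association and $\eta\ge0$. Hence
$$\mathbb E[F\,T(\nabla v)]\le C/s.$$

The symmetric part of $\nabla v$ is the horizontal block $-x_d\nabla^2\eta$. Define the $m\times m$ random matrices
$$X=\Big(\int\psi_s(x')\,x_d\;d\widehat T_{ij}\Big)_{i,j\le m},\qquad\widetilde F=-\int(\nabla^2g_\lambda*\psi_s)(y)\,F(y)\,dy,$$
where $X$ is cut off in the same way. By stationarity and $\mathbb EF=0$, the last inequality becomes
$$\mathbb E[\widetilde F:X]\le C/s.\tag{4.4}$$

The matrix $\widetilde F$ has mean zero and depends only on the particles with $|x_d|\le s/2$. By Appendix D it satisfies (4.3), uniformly in $\lambda$. Furthermore, with $\bar F=(F*\psi_s)(0)$, the mean ergodic theorem gives
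$$\operatorname{tr}\widetilde F=\bar F-(\lambda g_\lambda*\psi_s*F)(0)\longrightarrow\bar F\quad\text{in }L^2\text{ as }\lambda\downarrow0.\tag{4.5}$$

We will show that the left side of (4.4) is at least a constant times $s^2\beta=as^{-1/2}$, which is impossible.

**Step 4: Small and large heights.** Take a smooth dyadic partition of unity $\sum_j\theta(2^{-j}y)=1$ on $\mathbb R\setminus\{0\}$, with $\theta\ge0$ even and supported in $\{1/2\le|y|\le2\}$. For $t\in s2^{\mathbb Z}$, let $X_t$ be $X$ with the factor $\theta(x_d/t)$ inserted. The terms with $t\le1$ are combined into one, which is bounded in $L^4$. Fix a power $K\ge64$ of $2$.

Let $1<t<s/K$. Cover the support of $X_t$ by $C(s/t)^m$ cubes of side comparable to $t$. By (3.1) and (4.1),
$$\|X_t\|_4\le Ct\big((at^{-5/2})^{1/4}+t^{-1}\log^d(2t)\big)\le Ca^{1/4}t^{3/8}.$$
Using (4.3) with $p=4/3$,
$$\sum_{t<s/K}|\mathbb E[\widetilde F:X_t]|\le CK^{-3/8}as^{-1/2}.\tag{4.6}$$

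Let $t>Ks$. Terms with $t>2M+2$ contribute nothing, by independence. Split each remaining $X_t$ into boundedly many pieces $X'$, each supported in a cube $Q$ of side comparable to $t$ with $4Q\subset\{|x_d|\ge t/4\}$. Then $\widetilde F$ is $\mathcal G_{4Q}$-measurable. Let $\mathcal E=\{\Gamma_{4Q}\cap2Q\ne\emptyset\}$, so that $\mathbb P(\mathcal E)\le Cat^{-5/2}$.

By (3.2), the complement of $\mathcal E$ contributes at most $Ce^{-ct}$ to $\mathbb E[\widetilde F:X']$. On $\mathcal E$, cover the support of $X'$ by $Ct/s$ cubes of side comparable to $s$. By (3.1),
$$|X'|\le C(t^2/s)(1+Z),\qquad\|Z\|_{60}\le Cs^{-1/2}.$$
Hölder's inequality and $a\ge1$ give
$$\|\mathbf 1_{\mathcal E}X'\|_{6/5}\le C\frac{t^2}s(at^{-5/2})^{5/6}\big(1+t^{1/24}s^{-1/2}\big)\le C\frac{t^2}s(at^{-5/2})^{5/6}\Big(\frac ts\Big)^{1/24}.$$
Multiplying by $\|\widetilde F\|_6\le Cs\beta^{1/6}$ yields $Cas^{-1/2}(t/s)^{-1/24}$. Therefore
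$$\sum_{t>Ks}|\mathbb E[\widetilde F:X_t]|\le CK^{-1/24}as^{-1/2}.\tag{4.7}$$

**Step 5: Intermediate heights.** Let $X^\circ=\sum_{s/K\le t\le Ks}X_t$. It contains the cut-off $\vartheta(x_d/s)$, where $\vartheta\ge0$ and $\vartheta=1$ on $[1,2]$. Write $X^\circ=YI+X''$ with $X''$ traceless. Let $\mathcal B$ be the event that $u\ne\mathrm{sign}\,x_d$ somewhere in
$$[-4s,4s]^m\times\{s/(4K)\le|x_d|\le4Ks\}.$$
By (4.1), $\beta\le\mathbb P(\mathcal B)\le C_K\beta$.

Off $\mathcal B$, (3.1) gives $\|\mathbf 1_{\mathcal B^c}X^\circ\|_4\le C_K\log^ds$. By (4.3), the contribution of $\mathcal B^c$ is at most $C_Ka^{3/4}s^{-7/8}\log^ds=o(as^{-1/2})$.

Conditionally on $\mathcal B$, pass to a subsequence as in Step 2. By (4.2) and Lemma 3.2,
$$X''/s\to0,\qquad Y/s\to-\sigma h\,\vartheta(h),\qquad\bar F/s\to-2\varrho\int_0^hf ,$$
and all three sequences are bounded in $L^4$. By (4.3) with $p=2$, it follows that $\mathbb E[\widetilde F:X'';\mathcal B]=o(s^2\beta)$, uniformly in $\lambda$.

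The product of the last two limits is nonnegative. When $1\le h\le2$, it is at least a positive constant independent of $K$. Consider the event $\{u(se_d)\ne1,\ u(2se_d)=1\}\subset\mathcal B$. By the maximality of $s$, its probability is at least $(1-2^{-5/2})\beta$. By Theorem 3.5(i), it forces $1\le h\le2$ in the limit. Hence
$$\mathbb E[\bar FY;\mathcal B]\ge(c_0-o(1))\,s^2\beta,$$
with $c_0>0$ independent of $K$.

Now let $\lambda\downarrow0$ in (4.4), for fixed $M$, and use (4.5)–(4.7). We obtain
$$\big(c_0-CK^{-1/24}-o(1)\big)\,as^{-1/2}\le C/s .$$
For large $K$ this contradicts $a\to\infty$ and $s\to\infty$. ∎

### 4.3 Breaking of translation symmetry

We now prove Theorem 1.2. By Proposition 4.1, (4.1) holds with a constant $a\ge1$ that does not depend on $M$.

Let $x_d=t$ be large, with $t\le M/2$. Let $Q$ be a cube of side about $t/20$ centred at $x$. Except with probability $Ct^{-5/2}$, we have $u_{4Q}=1$ on $2Q$. On this event, the proof of Lemma 2.4 identifies the conditional law given $\mathcal G_{4Q}$ with a pure system that has no frozen cell in $\frac32Q$. By Lemma 2.3(a), this law is within $Ce^{-ct}$ of $\mu^+$ on $\Delta(x)$. Thus
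$$\|\nu_M-\mu^+\|_{\Delta(x)}\le Ct^{-5/2},$$
and the bound for negative $x_d$ follows by symmetry.

By Poisson domination, $(\nu_M)$ has subsequences converging on all local events. Any limit $\nu$ is a Gibbs measure, because $\phi$ has finite range. It inherits the symmetries of $\nu_M$ and the last bound. If $\nu$ were invariant under a translation with a vertical component, iterating that translation in both directions would give $\mu^+=\mu^-$. This proves (a).

For (b), rotate $\nu$ so that $e_d$ becomes $n$. For $\chi$ supported in a small ball off the hyperplane $\{x\cdot n=0\}$, the stated convergence follows from (a), Lemma 2.3(c) and the Borel–Cantelli lemma. Poisson domination controls the particles near the hyperplane. So the convergence holds almost surely for a countable dense family of $\chi$, and hence for all $\chi$.

This is a tail event, so it has probability one under almost every extremal component of $\nu$. Different vectors $n$ give mutually singular measures, since $\varrho>0$. None of them is translation invariant: by uniform integrability, the mean density of $\mathfrak s$ approaches $\varrho$ on one side and $-\varrho$ on the other. ∎

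## Appendix

### A. Monotonicity

Consider two types with bounded, compactly supported activity functions $z_\pm$, and a nonnegative potential between unlike particles. The Gibbs distribution is dominated, as a set of points, by the Poisson process. In the order of Section 1.3 it is positively associated, stochastically increasing in $z_+$, and stochastically decreasing in $z_-$ [LM72, GK97]. Boundary conditions and frozen sets are special choices of $z_\pm$.

Monotone limits therefore give maximal and minimal Gibbs measures, which inherit the symmetries that preserve the types. Ordered measures admit a monotone coupling. Every Gibbs measure satisfies the Georgii–Nguyen–Zessin equation
$$\mathbb E\sum_{y\in\omega_\pm}G(y,\omega)=z\int\mathbb E\big[G(y,\omega\cup y)\,e^{-\Phi_\pm(y)}\big]\,dy,\tag{A1}$$
where $y$ is added with type $\pm$ and ranges over the set where that type is allowed.

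### B. Sets of cells

**(B1)** If a finite set $X$ and its complement are connected, then $\partial X$ and $\partial(X^c)$ are connected. This is the unicoherence of $\mathbb R^d$; see also [Tim13].

**(B2)** $|X|\le C|\partial X|^{d/(d-1)}$ for every finite $X$.

**(B3)** At most $2^{3^dg}$ connected sets of $g$ cells contain a given cell. At most $2^{3^d(g+|Y|)}$ sets of $g$ cells have all their components meeting or adjacent to a given set $Y$. Both bounds follow by revealing the set one neighbour at a time.

### C. Sets of finite perimeter

Let $E\subset\mathbb R^d$ have locally finite perimeter. We use three facts [AFP00, Theorems 2.56, 3.59, 3.61].

- At each point of the reduced boundary $\partial^*E$, the blow-ups of $E$ converge to a half-space, and those of $\mathcal H^m|_{\partial^*E}$ converge to the area measure of its boundary (De Giorgi).
- The set of points where $E$ has neither density $0$ nor density $1$ differs from $\partial^*E$ by an $\mathcal H^m$-null set (Federer).
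- A Radon measure concentrated on $\Sigma$ that gives mass at most $C\rho^m$ to balls of radius $\rho$ is at most $C'\mathcal H^m|_\Sigma$.

### D. Singular integrals

For $1<p<\infty$, convolution with $\partial_i\partial_jg_\lambda*\psi_s$ is bounded on $L^p(\mathbb R^m)$, uniformly in $\lambda$ and $s$. Indeed, it is a product of two Riesz transforms [Ste70, Chapter III] with convolutions by $\delta_0-\lambda g_\lambda$ and by $\psi_s$.

If convolution with $k\in L^1(\mathbb R^m)$ has norm $N$ on $L^p(\mathbb R^m)$, then every stationary measurable field satisfies
$$\Big\|\int k(y)F(-y)\,dy\Big\|_{L^p(\mathbb P)}\le N\|F(0)\|_{L^p(\mathbb P)}.$$
This is the transference principle [CW77].

## References

[AE17] S. Adams, M. Eyers, *The Widom–Rowlinson model on the Delaunay graph*, arXiv:1705.07649.

[AFP00] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

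[AGP26] A. Adhikari, R. Gheissari, R. Peled, *On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces*, arXiv:2609.01499.

[All72] W. K. Allard, Ann. of Math. 95 (1972), 417–491.

[BIV00] T. Bodineau, D. Ioffe, Y. Velenik, J. Math. Phys. 41 (2000), 1033–1098.

[BLPO79] J. Bricmont, J. L. Lebowitz, C.-E. Pfister, E. Olivieri, Comm. Math. Phys. 66 (1979), 1–20.

[BLS65] F. P. Buff, R. A. Lovett, F. H. Stillinger, Phys. Rev. Lett. 15 (1965), 621–623.

[CCK95] J. T. Chayes, L. Chayes, R. Kotecký, Comm. Math. Phys. 172 (1995), 551–569.

[CW77] R. R. Coifman, G. Weiss, *Transference Methods in Analysis*, AMS, 1977.

[DH18] D. Dereudre, P. Houdebert, *Sharp phase transition for the continuum Widom–Rowlinson model*, arXiv:1807.04988.

[Dob72] R. L. Dobrushin, Theory Probab. Appl. 17 (1972), 582–600.

[Geo99] H.-O. Georgii, *Phase transition and percolation in Gibbsian particle models*, arXiv:math/9910005.

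[GH96] H.-O. Georgii, O. Häggström, Comm. Math. Phys. 181 (1996), 507–528.

[GK97] H.-O. Georgii, T. Küneth, J. Appl. Probab. 34 (1997), 868–881.

[JL26] J. Jiang, S. Lang, *No roughening transition for the Ising model on $\mathbb Z^d$ with $d\ge4$*, arXiv:2611.27805.

[LL72] J. L. Lebowitz, E. H. Lieb, Phys. Lett. A 39 (1972), 98–100.

[LM72] J. L. Lebowitz, J. L. Monroe, Comm. Math. Phys. 28 (1972), 301–311.

[Mer68] N. D. Mermin, Phys. Rev. 176 (1968), 250–254.

[MMR92] A. Messager, S. Miracle-Solé, J. Ruiz, J. Stat. Phys. 67 (1992), 449–470.

[Ric06] T. Richthammer, *Translation-invariance of two-dimensional Gibbsian systems of particles with internal degrees of freedom*, arXiv:math/0603140.

[Rue71] D. Ruelle, Phys. Rev. Lett. 27 (1971), 1040–1041.

[Ste70] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[Tim13] Á. Timár, Proc. Amer. Math. Soc. 141 (2013), 475–480.

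[TZ72] D. G. Triezenberg, R. Zwanzig, Phys. Rev. Lett. 28 (1972), 1183–1185.

[Wer76] M. S. Wertheim, J. Chem. Phys. 65 (1976), 2377–2381.

[WR70] B. Widom, J. S. Rowlinson, J. Chem. Phys. 52 (1970), 1670–1684.
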